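# Dörfler marking is instance optimal: adaptive planewave and finite element methods for source and eigenvalue problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard adaptive Galerkin loop with Dörfler marking and no coarsening is instance optimal. At every step its error is at most a constant times the best error achievable with a fixed fraction of its degrees of freedom. This holds for every bulk parameter, for planewaves, and for Lagrange finite elements of any degree in any dimension $d\ge2$. It covers source problems, eigenvalue clusters and nondegenerate Kohn–Sham states. For planewave approximations of Schrödinger and Kohn–Sham eigenproblems, both constants tend to 1. We also prove instance optimality of the unmodified maximum strategy in every dimension, for linear elements with facet-interior refinement.

## 1. Introduction

Dai, Pan, Yang and Zhou [DPYZ] proved that an adaptive planewave method for eigenvalue clusters is *rate optimal*. If the best error with $m$ planewaves is $O(m^{-s})$, the bulk parameter is small and the initial basis is rich enough, then the method converges like $O(m^{-s})$.

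Rate optimality does not capture exponential convergence, which is a main reason for using planewaves. Nor does it compare a computed space with the best space of similar size. The stronger property is *instance optimality*: for every solution and at every step,

$$\text{error with } m \text{ adaptively added unknowns}\ \le\ C_1\cdot\text{best error with } m/C_2 \text{ added unknowns}.$$

### Best previous results

- **Rate optimality for finite elements** is due to Binev, Dahmen and DeVore [BDD] with coarsening, and to Stevenson [S1] without it; see also [CKNS, CFPP]. Diening and Storn [DS] recently removed the smallness condition on the bulk parameter. Li [L] proved rate optimality of maximum marking and records that its instance optimality beyond two dimensions is open.
- **Instance optimality without coarsening** was proved by Diening, Kreuzer and Stevenson [DKS] for the two-dimensional Poisson problem with a specially modified maximum strategy. The extensions [KS, IP] are also two-dimensional and use that strategy. Other instance optimal methods use coarsening; a recent example is [FGN].
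- **For Fourier methods**, Canuto, Nochetto and Verani [CNV] use coarsening to obtain optimal exponential rates. The coarsening-free analysis in [CNSV] turns a best rate $e^{-cm^\alpha}$ into $e^{-\bar cm^{\bar\alpha}}$, where $\bar\alpha$ may be smaller than $\alpha$.
- **For eigenvalue problems**, the known optimality results for the standard loop give algebraic rates for small bulk parameters. See [DXZ, G, BD] for finite elements, [CDGHZ] for Kohn–Sham finite elements, and [DPYZ] for linear planewave problems.

### What is new

1. The standard adaptive finite element method with Dörfler marking is instance optimal in every dimension $d\ge 2$, for every degree and every bulk parameter (Theorem 1).
2. The same holds for planewaves with variable coefficients (Theorem 2). In particular, the exponent $\alpha$ is not degraded.
3. Both results hold for eigenvalue clusters and for Kohn–Sham equations (Theorem 3).
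4. The algorithm of [DPYZ] and its Kohn–Sham version asymptotically match best $m$-term approximation, with both constants tending to 1 (Theorem 4).
5. Unmodified maximum marking, as analysed in [L], is instance optimal in every dimension (Theorem 5).

These theorems count degrees of freedom, not arithmetic operations. For eigenproblems we assume a sufficiently fine initial space, as [DPYZ] does.

### Method

The classical proof compares the current space with its union with an optimal space. Each step is then charged the full size of the optimal space. We first intersect the optimal space with the space that the algorithm itself produces a fixed number of steps later. Each optimal degree of freedom is then charged only a bounded number of times.

Charging work to the captured part of a competitor is an idea from the analysis of orthogonal matching pursuit [Z, CDD]. The use of the lattice of meshes comes from [DKS], and our inequality (H1) is a weak relative of their lower diamond estimate. Treating an eigenproblem as a perturbed source problem follows [DXZ, DPYZ].

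## 2. Setting and results

Let $X$ be a real Hilbert space with inner product $a$, norm $\|\cdot\|_a$ and associated operator $A:X\to X'$. Let $P_Y$ be the $a$-orthogonal projection onto a subspace $Y$. We work with rows $U=(u_1,\dots,u_N)\in X^N$. Operators act componentwise, and squared norms are summed over components. The source problem is $AU=F$.

For a nonnegative sequence $\eta$, we write $\|\eta\|$ for its $\ell^2$ norm and $\eta(R)$ for the $\ell^2$ norm of its restriction to $R$.

### 2.1 The two discretizations

**Finite elements.** Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz polyhedron, $X=H^1_0(\Omega)$ and $A=-\Delta$. Let $F\in L^2(\Omega)^N$.

Fix a conforming simplicial mesh $\mathcal T_{\rm in}$, initialized for newest vertex bisection as in [DGS] or, if $d=2$, as in [BDD]. Let $\mathbb T$ be the uniformly shape regular family of its conforming bisection refinements, and put $|\mathcal T|=\#\mathcal T-\#\mathcal T_{\rm in}$.

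Let $X_{\mathcal T}\subset X$ be the Lagrange space of degree $p\ge1$, with projection $P_{\mathcal T}$. For $K\in\mathcal T$, $h_K=\operatorname{vol}(K)^{1/d}$ and $V\in X_{\mathcal T}^N$, set

$$\eta_{\mathcal T}(K;V,F)^2=h_K^2\|F+\Delta V\|_{L^2(K)}^2+h_K\|[\partial_nV]\|_{L^2(\partial K\cap\Omega)}^2 .$$

The exact indicators are $\eta_{\mathcal T}=\eta_{\mathcal T}(\cdot\,;P_{\mathcal T}U,F)$. For a fixed $r\ge p-1$, the total error is

$$\operatorname{err}(\mathcal T)^2=\|U-P_{\mathcal T}U\|_a^2+\sum_{K\in\mathcal T}h_K^2\min_{Q\in\mathbb P_r^N}\|F-Q\|_{L^2(K)}^2 .$$

Refinement produces the coarsest conforming refinement in which all marked elements are bisected.

**Planewaves.** Let $\Omega=(\mathbb R/2\pi\mathbb Z)^d$, $d\ge1$, $X=H^1(\Omega)$ and $A=-\operatorname{div}(\mathbf a\nabla\,\cdot)+a_0$. Here $\mathbf a$ is continuous, symmetric and positive definite, and $a_0>0$ is continuous. Let $F\in (X')^N$.

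For a finite set $G=-G\subset\mathbb Z^d$ containing $0$, let $X_G$ be the real trigonometric polynomials with frequencies in $G$, with projection $P_G$. The indicators are indexed by the pairs $\pm g$ outside $G$:

$$\eta_G(\pm g;V,F)^2=\frac{2\,|\widehat{(F-AV)}(g)|^2}{1+|g|^2},\qquad \eta_G=\eta_G(\cdot\,;P_GU,F).$$

Refinement adds the marked pairs to $G$. We write $\Pi_G$ for Fourier truncation to $G$.

### 2.2 The adaptive loop

Fix $\theta\in(0,1)$, $C_{\rm mark}\ge1$ and a tolerance $\zeta\ge0$. Start from any $\mathcal T_0\in\mathbb T$, or any $G_0$. At step $\ell$, let $\eta_\ell$ denote the exact indicators and proceed as follows.

1. Compute $\tilde\eta_\ell\ge0$ with $\|\tilde\eta_\ell-\eta_\ell\|\le\zeta\|\eta_\ell\|$.
2. Choose $\mathcal M_\ell$ with $\tilde\eta_\ell(\mathcal M_\ell)\ge\theta\|\tilde\eta_\ell\|$, of cardinality at most $C_{\rm mark}$ times the minimum possible.
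3. Refine.

The standard method is the case $\zeta=0$. A positive tolerance allows inexact solves and truncated residuals. We regard the loop as infinite; it becomes stationary if the indicators vanish. Put

$$\zeta_\theta=\tfrac14\min\{\theta,1-\theta\}.$$

**Theorem 1 (finite elements).** Let $\theta\in(0,1)$ and $\zeta\le\zeta_\theta$. There are constants $C_1,C_2,C_3$, depending only on $\mathcal T_{\rm in},p,r,N,\theta,C_{\rm mark}$, such that for every $n$ and every refinement $\mathcal T\in\mathbb T$ of $\mathcal T_0$,

$$C_2|\mathcal T|\le|\mathcal T_n|\quad\Longrightarrow\quad \operatorname{err}(\mathcal T_n)\le C_1\operatorname{err}(\mathcal T),\tag{1}$$

$$C_3\,\#\mathcal T\le\#\mathcal T_n\quad\Longrightarrow\quad \operatorname{err}(\mathcal T_n)\le \operatorname{err}(\mathcal T).\tag{2}$$

**Theorem 2 (planewaves).** Let $\theta\in(0,1)$ and $\zeta\le\zeta_\theta$. There are constants $C_1,C_2$, depending only on $A,\theta,C_{\rm mark}$, such that for every $n$ and every $G\supset G_0$,

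$$C_2\,\#(G\setminus G_0)\le\#(G_n\setminus G_0)\quad\Longrightarrow\quad\|U-P_{G_n}U\|_a\le C_1\|U-P_GU\|_a .\tag{3}$$

### 2.3 Eigenvalue problems

Let $H=L^2(\Omega)$, and let $V^TW$ be the matrix with entries $(v_i,w_j)_H$. In either setting, consider a solution $(U,\Lambda)\in X^N\times\mathbb R^{N\times N}$ of

$$AU+\mathcal N(U)=U\Lambda,\qquad U^TU=I.\tag{4}$$

We make two assumptions.

- **(E1)** The map $\mathcal N:X^N\to H^N$ is Fréchet differentiable at $U$, and $\mathcal N(VQ)=\mathcal N(V)Q$ for all $V$ and all orthogonal matrices $Q$.
- **(E2)** If $U^TW=0$ and $AW+\mathcal N'(U)W-W\Lambda=U\Xi$ for some matrix $\Xi$, then $W=0$.

*Linear clusters.* Let $\mathcal N(V)=\mathcal VV$, with $\mathcal V:X\to H$ bounded and symmetric. Let $U$ consist of orthonormal eigenfunctions of $A+\mathcal V$ for $\lambda_{k+1},\dots,\lambda_{k+N}$, where no other eigenvalue equals one of these. Then (E1) is clear.

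For (E2), the function $(A+\mathcal V-\lambda_{k+j})w_j$ lies in the span of $U$ and is orthogonal to it, so it vanishes. Hence $w_j$ lies in that span, and $w_j=0$. The setting of [DPYZ] is included, with $A=1-\Delta$.

*Kohn–Sham equations.* Let $d=3$ and

$$\mathcal N(V)=\mathcal VV+(w*|V|^2)V+\mu(|V|^2)V,$$

where $w$ is the Coulomb kernel, periodic in the planewave case. By Hardy's inequality, $\mathcal V$ may contain Coulomb singularities. Assume that $z\mapsto\mu(|z|^2)z$ is $C^1$ on $\mathbb R^N$ with derivative $O(1+|z|^2)$. An example is the exchange term $\mu(\rho)=-c\rho^{1/3}$.

Then (E1) holds. The Hartree term comes from a bounded trilinear map because $w\in L^2_{\rm loc}$, and the last term is $C^1$ from $L^6$ to $L^2$. Testing with $W$ shows that (E2) follows from the usual assumption that the Hessian is coercive on $\{U^TW=0\}$ [CCM].

*Discrete solutions.* A discrete solution on $Y$ is a pair $(U_Y,\Lambda_Y)$, with $U_Y\in Y^N$ and $U_Y^TU_Y=I$, that satisfies (4) when tested with $Y$. Put

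$$F=U\Lambda-\mathcal N(U),\qquad F_Y=U_Y\Lambda_Y-\mathcal N(U_Y).$$

The *eigenvalue loop* is the loop of §2.2 with $\eta_\ell$ replaced by the residual indicators $\eta(\cdot\,;U_Y,F_Y)$ on the current space $Y$. These do not change under $U_Y\mapsto U_YQ$.

In the analysis we therefore rotate $U_Y$ to minimize $\|U-U_Y\|_H$, which makes $U^TU_Y$ symmetric. We call $U_Y$ *admissible* if then $\|U-U_Y\|_a\le\delta$, where $\delta>0$ is the constant of Lemma 9.

A space is *sufficiently fine* if $\max h_K$ is small enough, or if $G$ contains a large enough ball. For linear clusters, the discrete eigenfunctions with indices $k+1,\dots,k+N$ are admissible on all sufficiently fine spaces [BO]. A nonlinear problem may have several solutions, and admissibility means that the solver stays near the chosen one; see [CCM, CGHYZ] for such discrete solutions.

**Theorem 3 (eigenvalue problems).** Assume (E1) and (E2). Let $\theta\in(0,1)$ and $\zeta\le\zeta_\theta/2$. Suppose that the eigenvalue loop starts from a sufficiently fine space and that its discrete solutions $U_n\in Y_n^N$ are admissible.

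**(a)** The conclusions of Theorem 1, respectively Theorem 2, hold with the same constants, and $\|U-U_n\|_a\le2\|U-P_{Y_n}U\|_a$.

**(b)** For a linear cluster, let $e(Y)=\sum_{j=1}^N(\lambda_{k+j}(Y)-\lambda_{k+j})$ be the eigenvalue error. In the finite element case, assume that $\mathcal V$ is multiplication by a piecewise polynomial on $\mathcal T_{\rm in}$ of degree at most $r-p$. Then

$$e(Y_n)\le 2C_1^2\,e(Y)$$

for every competing space $Y$ allowed in (1), respectively (3).

Thus the spectral gap and the nonlinearity affect only the required initial resolution and the radius $\delta$.

Call the marking *sorted* if $\mathcal M_\ell$ is the shortest initial segment of a decreasing ordering of $\tilde\eta_\ell$ that satisfies the Dörfler criterion. This is the usual implementation. Define the best $m$-term error

$$\sigma(m)=\min\{\|U-\Pi_GU\|_{H^1}: G=-G,\ \#G\le m\}.$$

**Theorem 4 (sharp constants).** In the planewave case of Theorem 3, let $A=1-\Delta$. Use sorted marking, with exact indicators or with tolerances tending to zero. Then for every $\varepsilon\in(0,1)$ and all sufficiently large $n$,

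$$\sigma(\#G_n)\le\|U-U_n\|_{H^1}\le(1+\varepsilon)\,\sigma\big((1-\varepsilon)\#G_n\big).$$

No decay law is assumed for $\sigma$, and the initial set does not depend on $\varepsilon$.

**Theorem 5 (maximum marking).** Consider the finite element source problem with $p=N=1$, $d\ge2$ and $\theta\in(0,1]$. Mark the elements with $\eta_\ell(K)\ge\theta\max_{K'}\eta_\ell(K')$. Refine each by a fixed number of bisection generations that creates a vertex inside each of its facets, and restore conformity. Then (1) holds with constants independent of $F$, $\mathcal T_0$ and $n$.

## 3. The counting argument

Let $\mathcal L$ be a family of finite sets closed under union and intersection, and let $E:\mathcal L\to[0,\infty)$. The key hypothesis is the *meet inequality*:

**(H1)** $E(S)\le C_{\rm m}\max\{E(S'),E(S'')\}$ whenever $S,S',S''\in\mathcal L$ and $S\supset S'\cap S''$.

**Lemma 6.** Assume (H1). Let $S_0\subset S_1\subset\cdots$ belong to $\mathcal L$, put $E_\ell=E(S_\ell)$, and let $m_\ell\ge0$. Suppose that, for some $q\in(0,1)$ and $C_{\rm lin},\kappa,B>0$:

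- **(L)** $E_{\ell+j}\le C_{\rm lin}q^jE_\ell$ for all $\ell,j\ge0$.
- **(C)** If $S\in\mathcal L$, $S\supset S_\ell$ and $E(S)\le\kappa E_\ell$, then $m_\ell\le B\,\#(S\setminus S_\ell)$.

Choose an integer $J\ge1$ with $C_{\rm m}C_{\rm lin}q^J\le\kappa$. Then for all $S^*\in\mathcal L$ and all $n$,

$$E_n\ge \frac{C_{\rm m}C_{\rm lin}}{\kappa}\,E(S^*)\quad\Longrightarrow\quad\sum_{\ell=0}^nm_\ell\le BJ\,\#(S^*\setminus S_0).$$

*Proof.* For $\ell\le n$, define

$$S=S_\ell\cup(S^*\cap S_{\ell+J})\in\mathcal L .$$

By the hypothesis and (L),

$$C_{\rm m}E(S^*)\le\kappa E_n/C_{\rm lin}\le\kappa E_\ell,\qquad C_{\rm m}E_{\ell+J}\le\kappa E_\ell .$$

So (H1) gives $E(S)\le\kappa E_\ell$, and (C) gives

$$m_\ell\le B\,\#\big(S^*\cap(S_{\ell+J}\setminus S_\ell)\big).$$

An element of $S^*$ lies in $S_{\ell+J}\setminus S_\ell$ for at most $J$ values of $\ell$, and for none if it lies in $S_0$. Summing over $\ell$ proves the claim. ∎

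In the applications, $S\in\mathcal L$ encodes a discrete space with exact indicators $\eta_S$, and $E(S)=\|\eta_S\|$. We use two further properties.

**(H2)** For each $\vartheta\in(0,1)$, every refinement sequence with $\eta_\ell(\mathcal M_\ell)\ge\vartheta\|\eta_\ell\|$ satisfies (L), with constants depending on $\vartheta$.

**(H3)** For each $\vartheta\in(0,1)$ there are $\kappa,B>0$ with the following property. If $S\subset S'$ and $E(S')\le\kappa E(S)$, then some set $R$ satisfies

$$\eta_S(R)\ge\vartheta\|\eta_S\|,\qquad \#R\le B\,\#(S'\setminus S).$$

**Proposition 7.** Assume (H1)–(H3) and $\zeta\le\zeta_\theta$. There are $C,C'\ge1$ such that the loop of §2.2 satisfies

$$E_n\ge C\,E(S^*)\quad\Longrightarrow\quad\sum_{\ell\le n}\#\mathcal M_\ell\le C'\,\#(S^*\setminus S_0).\tag{5}$$

*Proof.* The triangle inequality gives

$$\eta_\ell(\mathcal M_\ell)\ge(\theta(1-\zeta)-\zeta)\|\eta_\ell\|\ge\tfrac\theta2\|\eta_\ell\|,$$

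so (H2) gives (L).

Apply (H3) with $\vartheta=\theta+2\zeta\le(1+\theta)/2$. The resulting set $R$ satisfies

$$\tilde\eta_\ell(R)\ge(\theta+\zeta)\|\eta_\ell\|\ge\theta\|\tilde\eta_\ell\|.$$

Therefore $\#\mathcal M_\ell\le C_{\rm mark}\#R$, which is (C) with $m_\ell=\#\mathcal M_\ell$. Lemma 6 applies. ∎

## 4. Finite elements

### 4.1 Known tools

Let $\mathcal T'$ refine $\mathcal T$, and let $V,V'\in X_{\mathcal T}^N$. The following estimates are standard [CKNS]. They extend to systems by summing over components.

*Stability:*
$$\|\eta_{\mathcal T}(\cdot\,;V,F)-\eta_{\mathcal T}(\cdot\,;V',F')\|\le C\|V-V'\|_a+(\max_Kh_K)\|F-F'\|_{L^2}.\tag{6}$$

*Reduction:*
$$\|\eta_{\mathcal T'}(\cdot\,;P_{\mathcal T}U,F)\|^2\le\|\eta_{\mathcal T}\|^2-(1-2^{-1/d})\,\eta_{\mathcal T}(\mathcal T\setminus\mathcal T')^2.\tag{7}$$

*Equivalence with the total error, and discrete reliability:*
$$\|\eta_{\mathcal T}\|\simeq\operatorname{err}(\mathcal T),\qquad\|P_{\mathcal T'}U-P_{\mathcal T}U\|_a\lesssim\eta_{\mathcal T}(\mathcal T\setminus\mathcal T').\tag{8}$$

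The *closure estimate* [BDD, S2, DGS] says that any refinement sequence satisfies

$$|\mathcal T_n|\le C_{\rm cl}\Big(|\mathcal T_0|+\sum_{\ell<n}\#\mathcal M_\ell\Big).\tag{9}$$

It is usually stated for $\mathcal T_0=\mathcal T_{\rm in}$. The general case follows because $\mathcal T_0$ can be reached from $\mathcal T_{\rm in}$ by marking at most $|\mathcal T_0|$ elements, one at a time.

*Veeser's theorem* [V] states that for $v\in H^1_0(\Omega)$,

$$\|v-P_{\mathcal T}v\|_a^2\simeq\sum_{K\in\mathcal T}\min_{Q\in\mathbb P_p}\|\nabla(v-Q)\|_{L^2(K)}^2 ,\tag{10}$$

with constants depending only on $d$, $p$ and shape regularity.

Finally, we use *estimator concentration*, due to Diening and Storn [DS, §2.3 and §3.1]. For every $\epsilon>0$ there are $A_\epsilon,B_\epsilon$, independent of the data and the two meshes, such that some $R\subset\mathcal T$ satisfies

$$\#R\le A_\epsilon(\#\mathcal T'-\#\mathcal T),\qquad\eta_{\mathcal T}(\mathcal T\setminus R)^2\le\epsilon\|\eta_{\mathcal T}\|^2+B_\epsilon\|\eta_{\mathcal T'}\|^2.\tag{11}$$

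They state this for $N=1$. For systems, take the union of the $N$ sets.

### 4.2 Proof of Theorem 1

**The lattice.** Encode $\mathcal T$ by the set $S(\mathcal T)$ of all simplices bisected in producing it from $\mathcal T_{\rm in}$. Then $\#S(\mathcal T)=|\mathcal T|$, and refinement corresponds to inclusion. Union corresponds to the overlay of two meshes, which is conforming [S1, CKNS].

Intersection corresponds to the finest common coarsening $\mathcal T'\wedge\mathcal T''$. Each of its elements belongs to $\mathcal T'$ or to $\mathcal T''$. Each is also a union of elements of $\mathcal T'$, and a union of elements of $\mathcal T''$.

This partition is conforming. Take two of its elements $K,L$, with $K\in\mathcal T'$, say. Since $L$ is a union of elements of $\mathcal T'$, the set $K\cap L$ is a union of faces of $K$. It is convex, so it is empty or a single face of $K$. The same argument applies with $K$ and $L$ exchanged.

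Hence $\mathcal L=\{S(\mathcal T):\mathcal T\in\mathbb T\}$ is closed under union and intersection.

**(H1).** Define

$$\Sigma(\mathcal T)=\sum_{K\in\mathcal T}\Big(\min_{Q\in\mathbb P_p^N}\|\nabla(U-Q)\|_{L^2(K)}^2+h_K^2\min_{Q\in\mathbb P_r^N}\|F-Q\|_{L^2(K)}^2\Big).$$

By (8) and (10), $\Sigma(\mathcal T)\simeq\|\eta_{\mathcal T}\|^2$. Each summand depends only on $K$, and $\Sigma$ does not increase under refinement. So if $\mathcal T$ refines $\mathcal T'\wedge\mathcal T''$, then

$$\Sigma(\mathcal T)\le\Sigma(\mathcal T'\wedge\mathcal T'')\le\Sigma(\mathcal T')+\Sigma(\mathcal T'').$$

This proves (H1).

**(H2).** We recall the argument of [CKNS]. Put $t_\ell=\|U-P_{\mathcal T_\ell}U\|_a$. By (6), (7) and Galerkin orthogonality, there is $\rho=\rho(\vartheta)<1$ with

$$E_{\ell+1}\le\rho E_\ell+C(t_\ell^2-t_{\ell+1}^2)^{1/2}.$$

With $C_0=C^2/(1-\rho)$, convexity of the square gives

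$$E_{\ell+1}^2+C_0t_{\ell+1}^2\le E_\ell^2+C_0t_\ell^2-(1-\rho)E_\ell^2 .$$

By (8), $E_\ell^2+C_0t_\ell^2\simeq E_\ell^2$. This quantity therefore contracts by a fixed factor, and (L) follows.

**(H3).** In (11), take $\epsilon=(1-\vartheta^2)/2$ and $\kappa^2=\epsilon/B_\epsilon$.

Only large bulk parameters require (11). Applying (6) on $\mathcal T'$ to the common elements, and then (8), gives the classical estimate

$$\|\eta_{\mathcal T}\|\le\|\eta_{\mathcal T'}\|+C_*\,\eta_{\mathcal T}(\mathcal T\setminus\mathcal T').\tag{12}$$

This yields (H3) for $\vartheta<1/C_*$, with $R=\mathcal T\setminus\mathcal T'$.

**Conclusion.** Choose $C_1\ge1$ so large that $\operatorname{err}(\mathcal T_n)>C_1\operatorname{err}(\mathcal T)$ implies the premise of (5) for $S^*=S(\mathcal T)$. In that case (5) and (9) give

$$|\mathcal T_n|\le C_{\rm cl}\big(|\mathcal T_0|+C'(|\mathcal T|-|\mathcal T_0|)\big)\le C_{\rm cl}C'|\mathcal T|.$$

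Put $C_2=2C_{\rm cl}C'$. If also $C_2|\mathcal T|\le|\mathcal T_n|$, then $\mathcal T_n=\mathcal T=\mathcal T_{\rm in}$, which contradicts the strict inequality between the errors. This proves (1).

For (2), refine $\mathcal T$ a fixed number of times, marking all elements each time. By (H2), (8) and (9), this gives a mesh $\mathcal T'$ with

$$\operatorname{err}(\mathcal T')\le\operatorname{err}(\mathcal T)/C_1,\qquad\#\mathcal T'\le C''\#\mathcal T.$$

Take $C_3=C_2C''$ and apply (1) to $\mathcal T'$. ∎

### 4.3 Proof of Theorem 5

Assume $F\ne0$. In this subsection use

$$E(\mathcal T)^2=\|U-P_{\mathcal T}U\|_a^2+\sum_{K\in\mathcal T}h_K^2\|F\|_{L^2(K)}^2 .$$

This is positive and does not increase under refinement. Since $p=1$, it is equivalent to $\|\eta_{\mathcal T}\|^2$, so (H1) holds. The facet-interior vertices give the discrete lower bound

$$\eta_\ell(\mathcal M_\ell)^2\lesssim E_\ell^2-E_{\ell+1}^2 ;\tag{13}$$

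see [L, §4.2], which follows [MNS]. The closure estimate (9) holds with a larger constant.

Fix $k$ and $S\supset S_k$ with $E(S)\le\kappa E_k$. Let $\ell\ge k$ satisfy $E_\ell>E_k/2$. Then $E(S\cup S_\ell)\le2\kappa E_\ell$. For a small enough fixed $\kappa$, apply (12) to $S_\ell\subset S\cup S_\ell$. The refined elements lie in $S\setminus S_k$, so

$$E_k^2\lesssim\#(S\setminus S_k)\,\max_K\eta_\ell(K)^2 .$$

The marking rule and (13) now give

$$\#\mathcal M_\ell\lesssim\theta^{-2}\,\#(S\setminus S_k)\,\frac{E_\ell^2-E_{\ell+1}^2}{E_k^2}.$$

Summing,

$$\sum_{\ell\ge k:\ E_\ell>E_k/2}\#\mathcal M_\ell\lesssim\theta^{-2}\,\#(S\setminus S_k).\tag{14}$$

Such sets $S$ exist by uniform refinement, and every $\mathcal M_\ell$ is nonempty. So the error halves after finitely many steps. Put $k_0=0$, and let $k_{i+1}$ be the first index with $E_{k_{i+1}}\le E_{k_i}/2$.

The chain $(S_{k_i})_i$ satisfies (L). By (14), it satisfies (C) with $m_i=\sum_{k_i\le\ell<k_{i+1}}\#\mathcal M_\ell$. If $k_i\le n<k_{i+1}$, then $E_{k_i}\ge E_n$, so Lemma 6 gives (5). The conclusion of §4.2 then gives (1). ∎

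### 4.4 Other equations

The argument also upgrades the axiomatic theory of [CFPP].

**Corollary 8.** Consider any problem with solution $u\in H^1_0(\Omega)$ and discrete solutions $u_{\mathcal T}\in X_{\mathcal T}$ satisfying Céa's estimate $\|u-u_{\mathcal T}\|_a\lesssim\|u-P_{\mathcal T}u\|_a$. Suppose that its indicators satisfy

$$\|u-u_{\mathcal T}\|_a+\|\eta_{\mathcal T'}\|\lesssim\|\eta_{\mathcal T}\|,\qquad\eta_{\mathcal T}(\mathcal T\cap\mathcal T')\lesssim\|\eta_{\mathcal T'}\|+\|u_{\mathcal T}-u_{\mathcal T'}\|_a$$

whenever $\mathcal T'$ refines $\mathcal T$. Suppose also that the exact Dörfler loop satisfies (L), and that (H3) holds for $\vartheta=\theta$. Then (1) holds with $\|\eta_{\mathcal T}\|$ in place of $\operatorname{err}(\mathcal T)$.

For small $\theta$, all these hypotheses except Céa's estimate are consequences of the axioms in [CFPP].

*Proof.* Only (H1) needs checking. Let $\mathcal T=\mathcal T'\wedge\mathcal T''$. Céa's estimate and (10) give

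$$\|u-u_{\mathcal T}\|_a\lesssim\|u-u_{\mathcal T'}\|_a+\|u-u_{\mathcal T''}\|_a\lesssim\|\eta_{\mathcal T'}\|+\|\eta_{\mathcal T''}\|.$$

Hence

$$\|\eta_{\mathcal T}\|\le\eta_{\mathcal T}(\mathcal T\cap\mathcal T')+\eta_{\mathcal T}(\mathcal T\cap\mathcal T'')\lesssim\|\eta_{\mathcal T'}\|+\|\eta_{\mathcal T''}\|.$$

The first hypothesis on the indicators extends this bound to all refinements of $\mathcal T$. ∎

## 5. Planewaves: proof of Theorem 2

Encode $G$ by the set of pairs $\pm g\subset G\setminus\{0\}$. These sets are closed under union and intersection. The Fourier coefficients of the Galerkin residual vanish on $G$, so

$$\|\eta_G\|=\|F-AP_GU\|_{H^{-1}}\simeq\|U-P_GU\|_a\simeq\|U-\Pi_GU\|_{H^1}.\tag{15}$$

**(H1).** The square of the last quantity is a sum of fixed nonnegative terms over the complement of $G$. The complement of an intersection is the union of the complements, so (H1) follows.

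**(H2).** Let $G'$ be $G$ together with the marked pairs. Testing the residual with $X_{G'}$ gives

$$\|U-P_GU\|_a^2-\|U-P_{G'}U\|_a^2=\|P_{G'}U-P_GU\|_a^2\gtrsim\eta_G(\mathcal M)^2 .$$

With (15) and the Dörfler criterion, this is a uniform contraction.

**(H3).** Use coordinates in the $H^1$-orthonormal Fourier basis. Then $a$ is represented by a Hermitian operator $\mathbf A$ on $\ell^2(\mathbb Z^d)$ with spectrum in an interval $[\alpha_*,\alpha^*]\subset(0,\infty)$. If $\mathbf u$ represents $U$, the residual is

$$\mathbf r=\mathbf B_G\mathbf u,\qquad\mathbf B_G=\mathbf A-\mathbf A\Pi_G(\Pi_G\mathbf A\Pi_G)^{-1}\Pi_G\mathbf A,$$

where the inverse is taken on $\ell^2(G)$. We have $\mathbf B_G\Pi_G=0$ and $0\le\mathbf B_G\le\mathbf A$.

We approximate $\mathbf B_G$ in two steps. First replace the inverse by a polynomial in $\Pi_G\mathbf A\Pi_G$, using a polynomial uniformly close to $1/x$ on $[\alpha_*,\alpha^*]$. Then replace every factor $\mathbf A$ by the banded matrix obtained from uniform trigonometric approximations of $\mathbf a$ and $a_0$.

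Since $\Pi_G$ is diagonal and has norm one, both the error bounds and the bandwidth are independent of $G$. Thus for every $\epsilon>0$ there is a finite symmetric set $D_\epsilon$, independent of $G$, and a matrix $\mathbf B_{G,\epsilon}$ with

$$\|\mathbf B_G-\mathbf B_{G,\epsilon}\|\le\epsilon,\qquad\mathbf B_{G,\epsilon}(g,g')=0\ \text{ unless }g-g'\in D_\epsilon .$$

For $G'\supset G$, put $R=(G'\setminus G)+D_\epsilon$ and write

$$\mathbf r=\mathbf B_G\Pi_{G'\setminus G}\mathbf u+\mathbf B_G(I-\Pi_{G'})\mathbf u .$$

The vector $\mathbf B_{G,\epsilon}\Pi_{G'\setminus G}\mathbf u$ vanishes outside $R$. By (15),

$$\|(I-\Pi_R)\mathbf r\|\le\epsilon\|\Pi_{G'\setminus G}\mathbf u\|+\alpha^*\|(I-\Pi_{G'})\mathbf u\|\le C(\epsilon\|\eta_G\|+\|\eta_{G'}\|).$$

Choose $\epsilon$ and $\kappa$ with $C(\epsilon+\kappa)\le\sqrt{1-\vartheta^2}$. Since $\#R\le\#D_\epsilon\cdot\#(G'\setminus G)$, the pairs in $R\setminus G$ satisfy (H3).

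Finally, $\#(G_n\setminus G_0)=2\sum_{\ell<n}\#\mathcal M_\ell$. Proposition 7 and (15) give (3), as in §4.2. ∎

## 6. Eigenvalue problems

We show that the eigenvalue loop is a run of the source loop for the fixed problem $AU=F$, with inexact indicators. The tool is the following supercloseness estimate; see [HMW] for related results.

**Lemma 9.** Assume (E1) and (E2). There are $\delta,C>0$ with the following property. For every $\gamma>0$, all admissible solutions on sufficiently fine spaces $Y$ satisfy

$$\|U_Y-P_YU\|_a+\|F_Y-F\|_{X'}+\|U_Y-U\|_H\le\gamma\,t_Y,\qquad\|F_Y-F\|_H\le Ct_Y,\tag{16}$$

where $t_Y=\|U-P_YU\|_a$.

Along any nested sequence of sufficiently fine spaces with $t_{Y_\ell}\to0$, (16) holds with $\gamma=\gamma_\ell\to0$. The union of these spaces need not be dense.

*Proof.* Write $P=P_Y$, $t=t_Y$ and

$$W=U_Y-U,\qquad\Xi=\Lambda_Y-\Lambda,\qquad Z=U-PU,\qquad D=U_Y-PU=W+Z.$$

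Testing the discrete equation with $U_Y$ gives

$$\Lambda_Y=\big(a(u_{Y,i},u_{Y,j})\big)_{ij}+U_Y^T\mathcal N(U_Y),$$

and likewise for $\Lambda$. So $|\Xi|\lesssim\|W\|_a$ when $\delta$ is small. Put $\mathcal B(W,\Xi)=W\Lambda+U\Xi-\mathcal N'(U)W$. By (E1),

$$\|F_Y-F-\mathcal B(W,\Xi)\|_H\le\omega(\|W\|_a)\|W\|_a,\tag{17}$$

where $\omega$ is nondecreasing and independent of $Y$, with $\omega(s)\ge s$ and $\omega(0+)=0$.

The operator $\mathcal K=A^{-1}\mathcal B$ is compact into $X^N$, because $H$ embeds compactly in $X'$. Hence the map

$$(D,\Xi)\mapsto\big(D-\mathcal K(D,\Xi),\ U^TD\big)$$

is a compact perturbation of the identity on $X^N\times\mathbb R^{N\times N}$. It is injective: on its kernel, (E2) gives $D=0$, and then $U\Xi=0$. It is therefore bounded below.

We have $U=A^{-1}F$ and $U_Y=PA^{-1}F_Y$. By (17),

$$D=P\mathcal K(D,\Xi)-P\mathcal K(Z,0)+O\big(\omega(\|W\|_a)\|W\|_a\big).$$

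Orthonormality and the symmetry of $U^TU_Y$ give $2U^TW=-W^TW$. So $U^TD=U^TZ+O(\|W\|_a^2)$.

Set $\nu(Z)=\|\mathcal K(Z,0)\|_a+\|Z\|_H$. The lower bound for the map above yields

$$\|D\|_a+|\Xi|\lesssim\|(I-P)\mathcal K\|\,(\|D\|_a+|\Xi|)+\nu(Z)+\omega(\|W\|_a)\|W\|_a .$$

As the spaces become fine, $P\to I$ strongly, so $\|(I-P)\mathcal K\|\to0$ and the first term can be absorbed. Since $\|W\|_a\le\|D\|_a+t$ and $\nu(Z)\lesssim t$, a small enough fixed $\delta$ then gives $\|W\|_a\le Ct$. Together with (17), this proves the second bound in (16). It also gives

$$\|D\|_a+|\Xi|\lesssim\nu(Z)+\omega(Ct)\,t .$$

By (17) and $W=D-Z$, the same right-hand side bounds $\|F_Y-F\|_{X'}$ and $\|W\|_H$.

It remains to show that $\nu(Z)=o(t)$. If $\mathcal C$ is compact and orthogonal projections $Q$ tend strongly to zero, then $\|\mathcal CQ\|=\|Q\mathcal C^*\|\to0$. Apply this to the two compact operators defining $\nu$, with $Q=I-P$, so that $Z=QZ$. Since $t\to0$ as the spaces become fine, (16) follows.

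For a nested sequence, let $P_\infty$ project onto the closure of $\bigcup_\ell Y_\ell$. If $t_{Y_\ell}\to0$, then $P_\infty U=U$. The same argument applies with $Q=P_\infty-P_{Y_\ell}$. ∎

**Proof of Theorem 3.** All spaces in the loop contain the initial one, so Lemma 9 applies at every step. Let $\eta_\ell$ be the exact indicators of the source problem $AU=F$, and let $\eta^{\rm eig}_\ell$ be those of the eigenproblem. Recall that $t_{Y_\ell}\lesssim\|\eta_\ell\|$.

For finite elements, (6) and (16) give

$$\|\eta^{\rm eig}_\ell-\eta_\ell\|\le C\big(\gamma+\max_Kh_K\big)\|\eta_\ell\|.$$

For planewaves, the two residuals differ by $F_Y-F-A(U_Y-P_YU)$, so

$$\|\eta^{\rm eig}_\ell-\eta_\ell\|\le C\gamma\|\eta_\ell\|.\tag{18}$$

The computed indicators are within relative distance $\zeta_\theta/2$ of $\eta_\ell^{\rm eig}$. For a sufficiently fine initial space, it follows that $\|\tilde\eta_\ell-\eta_\ell\|\le\zeta_\theta\|\eta_\ell\|$ for all $\ell$. So Theorems 1 and 2 apply. Also $\|U-U_Y\|_a\le(1+\gamma)t_Y$ by (16). This proves (a).

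For (b), write $U_Y-U=(w_1,\dots,w_N)$. The trace of $\Lambda_Y$ does not change under rotation, so

$$e(Y)=\sum_j\langle(A+\mathcal V-\lambda_{k+j})u_{Y,j},u_{Y,j}\rangle=\sum_j\langle(A+\mathcal V-\lambda_{k+j})w_j,w_j\rangle .$$

Since $\mathcal V:X\to H$ is bounded, (16) gives

$$e(Y)=\|U_Y-U\|_a^2+O\big(\|U_Y-U\|_a\|U_Y-U\|_H\big)=(1+O(\gamma))\,t_Y^2$$

on every space containing the initial one.

In the finite element case, $F_Y$ is a piecewise polynomial of degree at most $r$. The oscillation part of $\operatorname{err}(\mathcal T)$ is therefore at most $(\max h_K)\|F-F_Y\|_H$. By (16),

$$t_Y\le\operatorname{err}(\mathcal T)\le(1+C\max h_K)\,t_Y .$$

Now (b) follows from (a). ∎

## 7. Sharp constants

For $A=1-\Delta$ we have $P_G=\Pi_G$. The exact source indicators are then the restrictions of one fixed sequence,

$$c(\pm g)^2=2(1+|g|^2)|\hat U(g)|^2 .$$

Small relative errors in the indicators can cause wrong indices to be selected, and these are never removed. We show that the total waste stays small, uniformly in the number of steps.

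**Proposition 10.** For all $\theta,\varepsilon\in(0,1)$ there is $\zeta>0$ with the following property. Let $c\in\ell^2(I)$ be nonnegative and put $E(S)=c(I\setminus S)$. Let $S_0=\emptyset$ and $S_{k+1}=S_k\cup\mathcal M_k$, where $\mathcal M_k$ is obtained by sorted marking of some $\tilde\eta_k\ge0$ on $I\setminus S_k$ with

$$\|\tilde\eta_k-c\|_{\ell^2(I\setminus S_k)}\le\zeta E_k,\qquad E_k=E(S_k).$$

Then for all $n$ and all $S^*\subset I$,

$$\#S^*\le(1-\varepsilon)\#S_n\quad\Longrightarrow\quad E(S^*)^2\ge(1-\varepsilon)E_n^2 .$$

*Proof.* Put

$$\beta=\sqrt{1-\theta^2},\qquad q=\sqrt{1-\theta^2/4},\qquad\Gamma=\frac{12}{\beta\sqrt\varepsilon}.$$

Choose $J$ with $q^J\le\beta/4$, and assume $\zeta\le\frac14\min\{\theta,\beta,\varepsilon/\Gamma\}$. As in Proposition 7, $c(\mathcal M_k)\ge\theta E_k/2$, so $E_{k+1}\le qE_k$.

Suppose that $S^*$ violates the implication. Then $m=\#S_n\ge1$ and $E_n>0$. Let $W\subset S_n$ consist of $\lceil\varepsilon m/2\rceil$ indices with the smallest values of $c$. Put $t=\max_Wc$ and $Z=S^*\setminus S_n$. We will show that too few indices of $W$ can have been marked.

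*Step 1: consequences of a better competitor.* Fewer than $\varepsilon m/2$ indices of $S_n$ have $c<t$, and $\#(S_n\setminus S^*)\ge\varepsilon m+\#Z$. Therefore

$$E_n^2\ge E(S^*)^2\ge c(S_n\setminus S^*)^2\ge t^2(\#Z+\varepsilon m/2).$$

Moreover,

$$c(Z)^2=E_n^2-E(S^*)^2+c(S_n\setminus S^*)^2\ge\varepsilon E_n^2+t^2\#Z .$$

Since $t\sqrt{\#Z}\le c(Z)\le E_n$, these inequalities imply

$$t\le\sqrt{\frac{2}{\varepsilon m}}\,E_n,\qquad c(Z)-t\sqrt{\#Z}\ge\frac\varepsilon2E_n .\tag{19}$$

For $k<n$, let $\tau_k=\min_{\mathcal M_k}\tilde\eta_k$. On $W\cap\mathcal M_k$ we have $\tilde\eta_k-c\ge\tau_k-t$. So whenever $\tau_k>t$,

$$\#(W\cap\mathcal M_k)\le\frac{\zeta^2E_k^2}{(\tau_k-t)^2}.\tag{20}$$

*Step 2: the steps with $E_k\le\Gamma E_n$.* The indices of $Z$ are unmarked at step $k$, so

$$c(Z)\le\tau_k\sqrt{\#Z}+\zeta\Gamma E_n .$$

With (19) and $\#Z\le m$, this gives $\tau_k-t\ge\varepsilon E_n/(4\sqrt m)$. By (20) and the geometric decay of $E_k$, these steps together mark at most

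$$\frac{16\,\zeta^2\Gamma^2}{\varepsilon^2(1-q^2)}\,m$$

indices of $W$.

*Step 3: the steps with $E_k>\Gamma E_n$.* Put $j=\min\{k+J,n\}$, so that $E_j\le\beta E_k/4$. Let $R\subset I\setminus S_k$ consist of the unmarked indices together with the last marked one.

Sorted marking gives $\tilde\eta_k\le\tau_k$ on $R$ and $\tilde\eta_k(R)\ge\beta\|\tilde\eta_k\|$. Splitting $R$ into its parts inside and outside $S_j$,

$$\beta(1-\zeta)E_k\le\tilde\eta_k(R)\le\tau_k\sqrt{\#(S_j\setminus S_k)}+E_j+\zeta E_k .$$

Hence

$$\tau_k\sqrt{\#(S_j\setminus S_k)}\ge\beta E_k/4 .$$

In particular, $\tau_k\ge3E_n/\sqrt{\varepsilon m}>2t$ by (19). So (20) gives

$$\#(W\cap\mathcal M_k)\le64\,\zeta^2\beta^{-2}\,\#(S_j\setminus S_k).$$

Each index of $S_n$ lies in at most $J$ of the sets $S_j\setminus S_k$. These steps therefore mark at most $64J\zeta^2\beta^{-2}m$ indices of $W$.

*Step 4: contradiction.* Every index of $W$ was marked at some step $k<n$. Thus

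$$\frac\varepsilon2\le\zeta^2\left(\frac{16\,\Gamma^2}{\varepsilon^2(1-q^2)}+\frac{64J}{\beta^2}\right).$$

This is false when $\zeta$ is small enough in terms of $\theta$ and $\varepsilon$. ∎

**Proof of Theorem 4.** The lower bound follows from the definition of $\sigma$.

Put $t_n=\|U-\Pi_{G_n}U\|_{H^1}$. If some $t_n$ vanishes, then $U_n=U$ from that step on by (16), and we are done. Otherwise $\#G_n\to\infty$, and $t_n\to0$ by the linear convergence established for Theorem 3.

By the last part of Lemma 9 and (18), the relative difference between the computed indicators and the exact source indicators tends to zero. Also $\|U-U_n\|_{H^1}=(1+o(1))\,t_n$.

Choose $k$ so large that Proposition 10, with $\varepsilon/2$ in place of $\varepsilon$, applies to the run from step $k$ on. Its index set $I$ consists of the pairs outside $G_k$. For large $n$, every symmetric $G$ with $\#G\le(1-\varepsilon)\#G_n$ satisfies

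$$\#(G\setminus G_k)\le(1-\varepsilon/2)\,\#(G_n\setminus G_k).$$

Therefore

$$(1-\varepsilon/2)^{1/2}\,t_n\le\|U-\Pi_{G\cup G_k}U\|_{H^1}\le\|U-\Pi_GU\|_{H^1}.$$

Minimize over $G$. Since $(1-\varepsilon/2)^{-1/2}<1+\varepsilon$, the upper bound holds for all large $n$. ∎
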